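\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,bm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{lemma*}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\CSD}{\mathsf{CSD}}
\newcommand{\PTR}{\mathsf{PTR}}
\newcommand{\IP}{\mathsf{IP}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\conv}{conv}

\title{A $d^{3/2}$ Lower Bound for Convex Set Disjointness,\\ Proper Learning of Halfspaces, and LP Feasibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
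\maketitle

\begin{abstract}
In \emph{Convex Set Disjointness} (CSD), Alice and Bob hold subsets of a public set of $n$ points in $\R^d$, and must find out whether the two convex hulls meet. This is the geometric form of two-party \emph{LP feasibility}. Braverman, Kol, Moran and Saxena placed its communication complexity between $\Omega(d\log(n/d))$ and $\tilde O(d^2\log n)$.

We prove a randomized lower bound of $\tilde\Omega(\min\{n,\ d^{3/2}\log n\})$ for all $n\ge d$, where the tilde hides powers of $\log d$. Thus the complexity is not near-linear in the dimension, and for $n\le d^{3/2}$ it is nearly optimal to send the whole input. The same bound holds for \emph{proper} learning of halfspaces. Since improper learning takes only $\tilde O(d\log n)$ bits, this answers a question of Braverman et al.\ in the negative. We also show that the cutting-plane protocol is nearly optimal on polynomial-size domains with margins as small as $2^{-\sqrt d}$. For $n>d^{3/2}$ and unrestricted margin, a gap of up to $\tilde O(\sqrt d)$ remains.

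The main tool is an \emph{Embedding Lemma}. It packs about $\sqrt d$ search problems, each of cost about $d\log n$, into one linear program with $d$ variables, by reusing the same variables at finer and finer scales.
\end{abstract}

\section{Introduction}

Fix a set $U$ of $n$ points in $\R^d$, known to two players. In the \emph{Convex Set Disjointness} problem $\CSD_U$, Alice receives $X\subseteq U$, Bob receives $Y\subseteq U$, and they communicate to determine whether $\conv(X)$ and $\conv(Y)$ are disjoint. Braverman, Kol, Moran and Saxena~\cite{BKMS} showed that $O(d^2\log d\log n)$ bits always suffice and that $\Omega(d\log(n/d))$ bits are sometimes necessary, and they asked for this gap to be narrowed. We raise the exponent of $d$ in the lower bound from $1$ to $3/2$. Below we describe what this means for \emph{distributed learning}, \emph{distributed optimization} and \emph{communication complexity}.

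Throughout, logarithms are binary, and $\tilde O,\tilde\Omega,\tilde\Theta$ hide powers of $\log d$ only.

\subsubsection*{Distributed Learning}

Suppose that each player holds labeled points of $U$, and that some halfspace agrees with all the labels. The players want a common classifier that makes no mistake on either sample. The protocol of~\cite{BKMS} finds one using $O(d\log d\log n)$ bits. It is \emph{improper}: the classifier is assembled from many pieces and need not be a halfspace. Whether a \emph{proper} protocol can be equally efficient was left open there.

\paragraph{Our Contribution.}
\emph{Proper learning of halfspaces requires $\tilde\Omega(d^{3/2}\log n)$ bits for every $n\ge d^{3/2}$}, even with randomization. Insisting on a halfspace therefore costs a factor of $\tilde\Omega(\sqrt d)$.

\subsubsection*{Distributed Optimization}

In two-party LP feasibility there is a public list of linear inequalities, each player holds some of them, and the question is whether the combined system has a solution. CSD is such a problem, with $d+1$ unknowns describing a separating hyperplane and $2n$ possible inequalities. Lower bounds for CSD therefore apply to LP feasibility.

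If the solution set is either empty or contains a ball of relative radius $\gamma$, the cutting-plane method decides feasibility with $O(d\log(1/\gamma)\log n)$ bits. This is the method behind the near-linear protocols for bipartite matching and negative cycles~\cite{BBEMN,CJSY}. When $n$ is polynomial in $d$, the earlier lower bound is only $\tilde\Omega(d)$. It leaves open the possibility that every linear program has a near-linear protocol, however small $\gamma$ is.

\paragraph{Our Contribution.}
\emph{LP feasibility requires $\tilde\Omega(d^{3/2})$ bits already when there are only $d^{3/2}$ possible constraints.} Moreover, on polynomial-size domains the factor $\log(1/\gamma)$ in the cutting-plane bound is necessary until it reaches $\sqrt d$.

\subsubsection*{Communication Complexity}

Both answers to $\CSD_U$ have certificates of $O(d\log n)$ bits. Disjointness is witnessed by one of the $O(n^d)$ ways to split $U$ with a hyperplane, and intersection by at most $d+2$ input points~\cite{BKMS}. On the other hand, certifying that two subsets of $[m]$ are disjoint takes $m$ bits. So embedding Set Disjointness, as was done in~\cite{BKMS}, cannot give more than $O(d\log n)$. We embed a \emph{pointer function} instead. Such functions were invented to have short certificates and still be hard to evaluate~\cite{GPW}.

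\begin{table}[h]
\centering\small
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Range} & \textbf{Upper bound} & \textbf{Earlier lower bound} & \textbf{This work}\\
\hline
$d\le n\le d^{3/2}$ & $n+1$ & $\tilde\Omega(d)$ \cite{BKMS} & $\tilde\Omega(n)$\\
$n\ge d^{3/2}$ & $\tilde O(d^2\log n)$ \cite{BKMS} & $\Omega(d\log n)$ \cite{BKMS} & $\tilde\Omega(d^{3/2}\log n)$\\
margin $\gamma$ & $\tilde O(d\log(1/\gamma))$ & $\tilde\Omega(d)$ \cite{BKMS} & $\tilde\Omega(d\log(1/\gamma))$\\
\hline
\end{tabular}
\caption{Bounds for the hardest $n$-point domain in $\R^d$. Upper bounds are deterministic and lower bounds are randomized. The last row is for $d^{3/2}\le n\le d^{O(1)}$ and $\log^C d\le\log(1/\gamma)\le\sqrt d$, where $C$ is an absolute constant.}
\end{table}

\subsubsection*{Organization}
Section~\ref{sec:results} states the results and Section~\ref{sec:related} discusses earlier work. Section~\ref{sec:overview} explains the ideas. The Embedding Lemma is proved in Section~\ref{sec:embedding}, and the communication bounds in Section~\ref{sec:proofs}.

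\section{Results}\label{sec:results}

We state the bounds for learning and for CSD first, and then the geometric lemma from which they follow. We write $D(f)$ for deterministic communication complexity and $R(f)$ for public-coin communication complexity with error $1/3$; see~\cite{KN}. In the theorems below, $C$ is a sufficiently large absolute constant.

\subsection{Learning Halfspaces}

In \emph{proper learning of halfspaces over $U$}, the players hold samples $S_a,S_b\subseteq U\times\{\pm1\}$, with the promise that some halfspace labels all of $S_a\cup S_b$ correctly. With probability at least $2/3$ they must output such a halfspace, restricted to $U$. As usual, the output is determined by the transcript and the public coins.

\begin{theorem}[Lower bound]\label{thm:learning}
For all $n\ge d\ge C$ there is a set $U$ of $n$ points in $\R^d$ such that every randomized protocol for proper learning of halfspaces over $U$ communicates at least $\min\{n,\ d^{3/2}\log n\}/\log^C d$ bits.
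\end{theorem}

\subsection{Convex Set Disjointness and LP Feasibility}

Let $\CSD_U(X,Y)$ be $1$ if the convex hulls are disjoint and $0$ otherwise.

\begin{theorem}[Lower bound]\label{thm:main}
For all $n\ge d\ge C$ there is a set $U$ of $n$ points in $\R^d$ with
\[
R(\CSD_U)\ \ge\ \frac{\min\{n,\ d^{3/2}\log n\}}{\log^C d}.
\]
\end{theorem}

Alice can always send $X$ using $n$ bits, so the worst-case complexity is $\tilde\Theta(n)$ throughout the range $d\le n\le d^{3/2}$.

Theorem~\ref{thm:main} is a special case of a bound that also tracks precision. For $U$ inside the Euclidean unit ball and $0<\gamma\le1$, let $\CSD_{U,\gamma}$ be the restriction of $\CSD_U$ to nonempty inputs whose convex hulls either intersect or are at distance at least $\gamma$.

\begin{theorem}[Lower bound with a margin]\label{thm:margin}
For all $n\ge d\ge C$ and all $\gamma$ with $\log(1/\gamma)\ge\log^C d$, there is a set $U$ of $n$ points in the unit ball of $\R^d$ with
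\[
R(\CSD_{U,\gamma})\ \ge\ \frac{\min\{n,\ d^{3/2}\log n,\ d\log(1/\gamma)\}}{\log^C d}.
\]
\end{theorem}

For comparison we record the standard cutting-plane bound.

\begin{proposition}[Upper bound with a margin]\label{prop:upper}
For every set $U$ of $n\ge2$ points in the unit ball of $\R^d$, we have $D(\CSD_{U,\gamma})=O(d\log(2/\gamma)\log n)$.
\end{proposition}

Hence, for $d\le n\le d^{O(1)}$ and $\log^Cd\le\log(1/\gamma)\le\sqrt d$, the worst-case complexity with margin $\gamma$ is $\tilde\Theta(\min\{n,\ d\log(1/\gamma)\})$, with or without randomization.

\subsection{Geometric Results}

We now describe the function that we embed. Let $k\ge2$ be a power of two. We identify $[k]$ with $\{0,1\}^{\log k}$ when convenient. The function uses a secret-sharing scheme in the style of Shamir~\cite{Shamir} and Franklin and Yung~\cite{FY}, whose standard proof is in Appendix~\ref{app:sharing}.

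\begin{lemma}[Secret sharing]\label{lem:sharing}
There are $L=O(k\log k)$, a Boolean circuit $\Dec:\{0,1\}^L\to[k]^k\times\{0,1\}$ of size $k\log^{O(1)}k$ and depth $\log^{O(1)}k$, and distributions $\cU$ and $\Enc(\sigma,a)$ on $\{0,1\}^L$, such that for all $\sigma\in[k]^k$ and $a\in\{0,1\}$:
\begin{enumerate}[(i)]
\item $\Dec(N)=(\sigma,a)$ for every $N$ in the support of $\Enc(\sigma,a)$;
\item any $k$ bits have the same joint distribution under $\Enc(\sigma,a)$ as under $\cU$.
\end{enumerate}
\end{lemma}

\begin{definition}[Staged pointer function]\label{def:ptr}
Let $1\le T\le k/2$. An input to $\PTR_{k,T}$ consists of $T$ \emph{stages}. Stage $t$ has a $k\times k$ Boolean matrix $Z_t$, with entry $Z_t(c,j)$ in column $c$ and row $j$, and a \emph{note} $N_{t,c}\in\{0,1\}^L$ for each column $c$. The input is \emph{legal} if there are columns $c_1,\dots,c_T$ such that, with $(\sigma_t,a_t)=\Dec(N_{t,c_t})$:
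\begin{enumerate}[(P1)]
\item column $c_t$ of $Z_t$ is all ones, and $Z_t(c,\sigma_t(c))=0$ for every $c\ne c_t$;
\item $c_1,\dots,c_T$ are distinct, and for each $c$ the rows $\sigma_1(c),\dots,\sigma_T(c)$ are distinct.
\end{enumerate}
The function is defined on legal inputs, where its value is $a_1\wedge\dots\wedge a_T$.
\end{definition}

By (P1), $c_t$ is the only all-ones column of $Z_t$, so the value is well defined. The input has $M=Tk(k+L)$ bits.

For a partial function $F$ on $M$ bits, $F\circ\IP_b$ is the following problem. Alice holds $x_1,\dots,x_M\in\{0,1\}^b$, Bob holds $y_1,\dots,y_M\in\{0,1\}^b$, and they must evaluate $F$ on the bits $\ip{x_i,y_i}\bmod 2$. We write $f\preceq g$ if each player can privately map an input of $f$ to an input of $g$ so that the value is preserved whenever $f$ is defined.

\begin{lemma}[Embedding Lemma]\label{lem:embedding}
There is a constant $C_0$ with the following property. Let $k$ be a sufficiently large power of two, let $1\le T\le k/2$ and $\beta\ge1$ be integers, and put $\ell=\log^{C_0}k$. Then there is a set $U$ of at most $4^\beta Tk^2\ell$ points in the unit ball of a space of dimension at most $k^2\ell$, such that
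\[
\PTR_{k,T}\circ\IP_{\beta\log^2k}\ \preceq\ \CSD_{U,\gamma}\qquad\text{for }\gamma=2^{-\beta T\ell}.
\]
\end{lemma}

The bound on the dimension does not grow with $T$ or $\beta$, whereas the problem on the left requires $\beta Tk^2$ bits of communication.

\section{Related Work}\label{sec:related}

The closest work is that of Braverman, Kol, Moran and Saxena~\cite{BKMS}, whose formulation we follow. CSD was introduced by Kane, Livni, Moran and Yehudayoff~\cite{KLMY}, who also connected it with proper learning. Separations between proper and improper distributed learning were known for other concept classes, such as parities~\cite{BBFM}. Dutta, Ghosh and Moran~\cite{DGM} state container bounds that remove the factor $\log d$ from both upper bounds of~\cite{BKMS}. We do not use their results. We know of no earlier lower bound for CSD beyond order $d\log n$.

Vempala, Wang and Woodruff~\cite{VWW} and Ghadiri et al.~\cite{GLPSWY} study distributed linear programming in terms of the bit length of the coefficients. In that setting every vector with short entries is a possible constraint, so $n$ is at least exponential in $d$. The cutting-plane protocols of Blikstad et al.~\cite{BBEMN} and Cheng, Jiang, Sawettamalya and Yu~\cite{CJSY} concern particular linear programs with polynomially many possible constraints. Theorem~\ref{thm:margin} limits this approach for general linear programs, and makes no claim about those graph problems.

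Our hard function is built from known ideas in query complexity. An all-ones column with pointers to a zero in every other column comes from G\"o\"os, Pitassi and Watson~\cite{GPW}; see also the variants of Ambainis et al.~\cite{ABBLSS}. Hiding a certificate at an address that is hard to find is the cheat-sheet method of Aaronson, Ben-David and Kothari~\cite{ABK}. Taking an AND of many copies is how~\cite{GPW} obtained a power-$3/2$ gap between communication and the logarithm of the partition number. This gap was extended to randomized protocols in~\cite{GJPW} and improved to $2-o(1)$ in~\cite{AKK}. We pass from queries to communication with the lifting theorem of Chattopadhyay, Filmus, Koroth, Meir and Pitassi~\cite{CFKMP}.

What is new here is the realization of such a function by a linear program of small dimension. Two of its ingredients are borrowed. Encoding symbols by points in convex position is also the basis of the lower bound in~\cite{BKMS}. Relaxing a sorting network into linear inequalities is due to Goemans~\cite{Goemans}; we use a cruder relaxation than his.

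\section{Proofs Overview}\label{sec:overview}

We first sketch the Embedding Lemma and then the communication bounds. Logarithmic factors are ignored in this section.

\subsection{The Embedding}

\paragraph{One Stage.}
Give each column $c$ a weight $u_c$, with total weight one. Give each position $(c,j)$ a small block of variables with a \emph{mass} $\mu_{c,j}$, and require $u_c\le\mu_{c,j}$. The players add constraints which together allow a block to have positive mass only if the corresponding matrix entry is $1$. This forces all the weight onto the all-ones column. A further $k$ variables then read and decode the note of that column.

This program has $k^2$ variables for a problem of query complexity $k^2$, so nothing has been gained yet. However, only one zero in each wrong column is needed to force the weight into place, and the correct note lists these zeros.

\paragraph{Releasing the Variables.}
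We therefore loosen the players' constraints at $(c,j)$ by a tiny $\eps$, \emph{unless the decoded note points to $(c,j)$}. This looks circular, since the note is selected by the weights. But suppose that weight $\eta$ lies on the wrong columns. Then the note is decoded with error at most $K\eta$, for some $K$ that does not depend on $\eps$. The constraints at the true zeros are then loosened by at most $\eps K\eta$, and this bounds the weight on the wrong columns by $\eps K'\eta$. For small $\eps$ it follows that $\eta=0$ \emph{exactly}.

So the stage is still solved. Now only $O(k)$ blocks are occupied: the all-ones column and the positions that the note points to. Every other block is free to hold anything of size at most $\eps$.

\paragraph{Many Stages.}
Stage $t$ runs in the same $k^2$ blocks, at scale $\eps^t$. It must avoid two kinds of occupied blocks. First, the all-ones columns of earlier stages carry masses that are much too large, so we switch off the constraints of stage $t$ in those columns. Second, each remaining column has $t-1$ blocks whose mass was forced to zero by earlier stages. So we compare the weight of a column with its $t$-th smallest mass, and not with its smallest. One sorting network per column supplies all these order statistics. There is room for $k/2$ stages, and each needs only $k$ variables of its own.

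\subsection{Convex Set Disjointness and Learning Halfspaces}

To rule out a column, a decision tree has to find a random zero or read much of a secret-shared note. Either costs $\Omega(k)$ queries, so a stage costs $\Omega(k^2)$ and $k/2$ stages cost $\Omega(k^3)$. Lifting multiplies this by the gadget length, which is about $\log n$. With $d\approx k^2$ we obtain $d^{3/2}\log n$. The bound transfers to proper learning because a halfspace that separates the two inputs proves that their convex hulls are disjoint.

\section{An Embedding Lemma for Pointer Functions}\label{sec:embedding}

This section proves Lemma~\ref{lem:embedding}. Section~\ref{sec:tools} shows how to simulate circuits and sorting networks by linear inequalities. Section~\ref{sec:lp} defines the linear program, Section~\ref{sec:analysis} analyzes it, and Section~\ref{sec:hulls} converts it into a pair of point sets.

An assignment satisfies an inequality $A\le B$ \emph{up to $\tau$} if $A\le B+\tau$.

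\subsection{Preliminaries on Linear Simulation}\label{sec:tools}

\paragraph{Circuits.}
Let $Q=2^\beta$ and $\Sigma=\{0,\dots,Q-1\}$, identified with $\{0,1\}^\beta$. We consider circuits whose wires carry symbols of $\Sigma$ and whose gates are arbitrary functions $\Sigma^2\to\Sigma$. Boolean circuits are a special case.

A \emph{copy} of a circuit has a \emph{mass} $\mu$, which is either a real variable or the constant~$1$, and two real variables $r',r''$ for every wire $r$. For $v\in\Sigma$ define the affine form
\[
\Delta(r,v)=r''-2v\,r'+v^2\mu .
\]
It measures how far the wire is from carrying $v$. For every gate $r=\phi(r_1,r_2)$ and all $v_1,v_2\in\Sigma$, the copy has the \emph{gate constraint}
\begin{equation}\label{eq:gate}
\Delta\bigl(r,\phi(v_1,v_2)\bigr)\ \le\ Q^2\bigl(\Delta(r_1,v_1)+\Delta(r_2,v_2)\bigr).
\end{equation}
For an input $w$ of the circuit, let $w_r$ be the resulting symbol on wire $r$. The copy \emph{runs on $w$} if $\mu\ge0$ and $(r',r'')=(\mu w_r,\mu w_r^2)$ for every wire. In that case
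\begin{equation}\label{eq:run}
\Delta(r,v)=\mu(w_r-v)^2\in[0,Q^2\mu].
\end{equation}

\begin{lemma}\label{lem:circuit}
Consider a copy of a circuit of depth at most $h$, and an input $w$.
\begin{enumerate}[(i)]
\item If the copy runs on $w$, then all its gate constraints hold.
\item Let $\theta\ge\tau\ge0$. If the gate constraints hold up to $\tau$, and $\Delta(r,w_r)\le\theta$ for every input wire $r$, then $\Delta(r,w_r)\le(3Q^2)^h\theta$ for every wire $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $(v_1,v_2)=(w_{r_1},w_{r_2})$, both sides of~\eqref{eq:gate} vanish. Otherwise, by~\eqref{eq:run}, the right side is at least $Q^2\mu$ and the left side is at most $Q^2\mu$.

(ii) Apply~\eqref{eq:gate} with $(v_1,v_2)=(w_{r_1},w_{r_2})$. A bound $\theta'\ge\theta$ on the two incoming wires gives the bound $2Q^2\theta'+\tau\le3Q^2\theta'$ on the outgoing wire. Now use induction on depth.
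\end{proof}

\paragraph{Sorting networks.}
Fix a sorting network on $k$ inputs with $O(k\log^2k)$ comparators and depth $O(\log^2k)$~\cite{Batcher}. Its \emph{relaxation} has one real variable per wire. A comparator with inputs $\alpha_1,\alpha_2$ and outputs $\alpha_{\rm lo},\alpha_{\rm hi}$ contributes the constraints
\[
\alpha_{\rm lo}\le\alpha_1,\qquad\alpha_{\rm lo}\le\alpha_2,\qquad\alpha_{\rm hi}\le\alpha_1+\alpha_2 .
\]
Call the inputs $\mu_1,\dots,\mu_k$, and call the outputs $\nu_1,\dots,\nu_k$, starting from the low end.

\begin{lemma}\label{lem:sort}
Suppose that the network has depth at most $h$.
\begin{enumerate}[(i)]
\item If the inputs are nonnegative, then running the network satisfies all the constraints and makes $\nu_t$ the $t$-th smallest input.
\item Let $\theta\ge\tau\ge0$. If the constraints hold up to $\tau$, and at least $t$ inputs are at most $\theta$, then $\nu_t\le3^h\theta$.
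\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because the maximum of two nonnegative numbers is at most their sum. For (ii), label $t$ of the small inputs by $0$ and the other inputs by $1$, and run the network on the labels. A low output is labeled $0$ only if one of its inputs is, and a high output only if both are. By induction, a wire of depth $i$ labeled $0$ has value at most $3^i\theta$. The $t$-th output is labeled $0$.
\end{proof}

\subsection{The Linear Program}\label{sec:lp}

Put $p=\log^2k$. Each input bit of $\PTR_{k,T}$ is the inner product modulo $2$ of a string of Alice and a string of Bob. We cut each of these strings into $p$ symbols of $\Sigma$.

\paragraph{Two circuits.}
The \emph{entry circuit} takes the $2p$ symbols that represent one bit, and outputs that bit. It uses $p$ gates for the inner products of corresponding symbols and $p-1$ XOR gates. The \emph{note circuit} takes the $2pL$ symbols that represent a note, computes its $L$ bits by entry circuits, and applies $\Dec$. It has size $k\log^{O(1)}k$.

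Let $h=\log^{O(1)}k$ be a positive integer that bounds the depths of both circuits and of the sorting network. Set
\[
K=4k(3Q^2)^h,\qquad\eps=K^{-9},\qquad\tau=\eps^{2T+1}.
\]

\paragraph{Variables.}
The program has the following variables.
\begin{itemize}
\item A \emph{weight} $u_{t,c}$ for each stage $t$ and column $c$.
\item For each stage $t$, a copy of the note circuit with mass $1$. Its output wires are $\mathsf{ans}_t$, for the bit $a$, and $\mathsf{ptr}_{t,c,i}$, for the $i$-th bit of the row $\sigma(c)$.
\item For each position $(c,j)\in[k]^2$, a copy of the entry circuit with variable mass $\mu_{c,j}$ and output wire $\mathsf{out}_{c,j}$. We call it \emph{block $(c,j)$}. Blocks are shared by all the stages.
\item For each column $c$, a relaxed sorting network with inputs $\mu_{c,1},\dots,\mu_{c,k}$ and outputs $\nu_{c,1},\dots,\nu_{c,k}$.
\end{itemize}
For a row $j$ with bits $j_1,\dots,j_{\log k}$, define the affine form
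\[
P_{t,c,j}=\sum_{i=1}^{\log k}\Delta(\mathsf{ptr}_{t,c,i},j_i).
\]
If the note circuit of stage $t$ runs on an input that decodes to $(\sigma,a)$, then $P_{t,c,j}$ is the Hamming distance between $j$ and $\sigma(c)$.

\paragraph{Public constraints.}
These are all the gate and comparator constraints, together with
\begin{align}
1&\le\textstyle\sum_c u_{t,c}&&\text{for all }t,\label{eq:total}\\
u_{s,c}+u_{t,c}&\le1&&\text{for all $c$ and all }s<t,\label{eq:once}\\
\mu_{c,j}&\le\Delta(\mathsf{out}_{c,j},0)&&\text{for all }c,j,\label{eq:one}\\
\eps^tu_{t,c}&\le\nu_{c,t}&&\text{for all }t,c,\label{eq:order}\\
1&\le\Delta(\mathsf{ans}_t,0)&&\text{for all }t.\label{eq:answer}
\end{align}

\paragraph{The players' constraints.}
To \emph{load} a sequence of symbols into a copy \emph{with slack $S$}, where $S$ is an affine form, means to impose $\Delta(r,v)\le S$ for every input wire $r$, with $v$ the symbol intended for that wire. Each such constraint depends on a single symbol, and it belongs to the player who holds that symbol. The players load their inputs as follows.
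\begin{itemize}
\item For all $t,c$, the symbols representing $N_{t,c}$ are loaded into the note circuit of stage $t$ with slack
\begin{equation}\label{eq:noteslack}
Q^2\sum_{c'\ne c}u_{t,c'} .
\end{equation}
\item For all $t,c,j$, the symbols representing $Z_t(c,j)$ are loaded into block $(c,j)$ with slack
\begin{equation}\label{eq:entryslack}
Q^2\Bigl(\eps^{t+1}P_{t,c,j}+\sum_{s<t}\eps^su_{s,c}\Bigr).
\end{equation}
\end{itemize}
By~\eqref{eq:run}, a copy that is running satisfies a set of loading constraints in either of two cases: it runs on the loaded symbols and $S\ge0$, or $S\ge Q^2\mu$.

\paragraph{Size.}
Since $T\le k$, the number of variables is at most $k^2\log^{O(1)}k$. There are at most $Q^2k^2\log^{O(1)}k$ gate and comparator constraints, and $O(Tk^2)$ constraints in \eqref{eq:total}--\eqref{eq:answer}. Each of the $2pM$ input symbols selects one of $Q$ possible loading constraints. So, over all inputs, at most $Q^2Tk^2\log^{O(1)}k$ different constraints can occur. All their coefficients, including the constant terms, have absolute value at most $K^2$.

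\subsection{Analysis}\label{sec:analysis}

Fix inputs of the players that represent a legal input of $\PTR_{k,T}$. Let $c_t,\sigma_t,a_t$ be as in Definition~\ref{def:ptr}.

\begin{lemma}[Completeness]\label{lem:complete}
If $a_1=\dots=a_T=1$, then the program has a solution with all variables in $[0,Q^2]$.
\end{lemma}

\begin{proof}
Set $u_{t,c_t}=1$ and $u_{t,c}=0$ for $c\ne c_t$. Let the note circuit of stage $t$ run on the symbols of $N_{t,c_t}$. For each $t$ and each row
\[
j\notin\{\sigma_1(c_t),\dots,\sigma_{t-1}(c_t)\},
\]
give block $(c_t,j)$ mass $\eps^t$ and let it run on the symbols of $Z_t(c_t,j)$. This is consistent because the columns $c_t$ are distinct. All other blocks run with mass zero, so their variables vanish. Finally, run the sorting networks.

The gate and comparator constraints hold by Lemmas~\ref{lem:circuit}(i) and~\ref{lem:sort}(i). Constraints \eqref{eq:total} and~\eqref{eq:once} are immediate, and \eqref{eq:answer} holds since $a_t=1$. Every block of positive mass outputs $1$ by (P1), which gives~\eqref{eq:one}. In column $c_t$, exactly $t-1$ masses are zero and the rest equal $\eps^t$, so $\nu_{c_t,t}=\eps^t$. This gives~\eqref{eq:order} for $c=c_t$, and for other columns its left side is zero.

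The slack~\eqref{eq:noteslack} is $0$ when $c=c_t$, and then the circuit runs on the loaded symbols. It is $Q^2$ when $c\ne c_t$. So all the notes are loaded correctly.

Every slack~\eqref{eq:entryslack} is nonnegative, so blocks of mass zero satisfy all their loading constraints. Consider a block $(c_t,j)$ of mass $\eps^t$, and the constraints that stage $t'$ places on it.
\begin{itemize}
\item If $t'=t$, the block runs on the loaded symbols.
\item If $t'>t$, the slack is at least $Q^2\eps^tu_{t,c_t}=Q^2\eps^t$.
\item If $t'<t$, then $j\ne\sigma_{t'}(c_t)$, so $P_{t',c_t,j}\ge1$. The slack is at least $Q^2\eps^{t'+1}\ge Q^2\eps^t$.
\end{itemize}
In each case the constraints hold.
\end{proof}

\begin{lemma}[Soundness]\label{lem:sound}
If some assignment satisfies all the constraints up to $\tau$, then $a_1=\dots=a_T=1$.
\end{lemma}

\begin{proof}
Fix such an assignment, and let
\[
\eta_t=\max\Bigl\{0,\ \max_{c\ne c_t}u_{t,c}\Bigr\}.
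\]
For $c=c_t$, the slack~\eqref{eq:noteslack} is at most $Q^2k\eta_t$. So each input wire $r$ of the note circuit of stage $t$ satisfies $\Delta(r,w_r)\le K(\eta_t+\tau)$, where $w$ is the sequence of symbols representing $N_{t,c_t}$. Lemma~\ref{lem:circuit}(ii) gives $\Delta(r,w_r)\le K^2(\eta_t+\tau)$ for all wires. In particular, for every $t$ and $c$,
\begin{equation}\label{eq:decoded}
\Delta(\mathsf{ans}_t,a_t)\le K^2(\eta_t+\tau)\qquad\text{and}\qquad P_{t,c,\sigma_t(c)}\le K^3(\eta_t+\tau).
\end{equation}

Put $\theta_t=\tau\eps^{-t}$. We prove by induction on $t=1,\dots,T$ that
\begin{enumerate}[(a)]
\item $\eps^t\eta_t\le\theta_t$, and
\item $\mu_{c,\sigma_t(c)}\le\theta_t$ for every $c\notin\{c_1,\dots,c_t\}$.
\end{enumerate}
Assume (a) and (b) for all stages before $t$; for $t=1$ there is nothing to assume. Write
\[
\xi=\theta_{t-1}+\eps^{t+1}\eta_t ,
\]
so that $\xi\ge\theta_s\ge\tau$ for $0\le s<t$. We will show that $\eps^tu_{t,c}\le K^8\xi$ for every $c\ne c_t$.

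\emph{Columns that were not selected earlier.} Let $c\notin\{c_1,\dots,c_t\}$ and $j=\sigma_t(c)$. By~\eqref{eq:decoded} we have $\eps^{t+1}P_{t,c,j}\le K^3\xi$. For $s<t$ we have $c\ne c_s$, so (a) gives $\eps^su_{s,c}\le\xi$. The slack~\eqref{eq:entryslack}, plus the error $\tau$, is therefore at most
\[
(Q^2K^3+Q^2k+1)\,\xi\le K^4\xi .
\]
The loaded symbols represent $Z_t(c,j)$, which is $0$ by (P1). Lemma~\ref{lem:circuit}(ii) gives $\Delta(\mathsf{out}_{c,j},0)\le K^5\xi$. Then~\eqref{eq:one} gives
\begin{equation}\label{eq:mass}
\mu_{c,\sigma_t(c)}\le K^5\xi+\tau\le K^6\xi .
\end{equation}
By (b), also $\mu_{c,\sigma_s(c)}\le\xi$ for every $s<t$. The rows $\sigma_1(c),\dots,\sigma_t(c)$ are distinct by (P2), so $t$ inputs of the sorting network of column $c$ are at most $K^6\xi$. Lemma~\ref{lem:sort}(ii) gives $\nu_{c,t}\le K^7\xi$. Now~\eqref{eq:order} gives $\eps^tu_{t,c}\le K^8\xi$.

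\emph{Columns that were selected earlier.} Let $c=c_s$ with $s<t$. By~\eqref{eq:total} we have $u_{s,c}\ge1-\tau-k\eta_s$, and so~\eqref{eq:once} gives $u_{t,c}\le2\tau+k\eta_s$. Using (a) for stage $s$,
\[
\eps^tu_{t,c}\le2\tau+k\eps^s\eta_s\le(k+2)\xi\le K^8\xi .
\]

\emph{Completing the induction.} The two cases together show that
\[
\eps^t\eta_t\ \le\ K^8\xi\ =\ K^8\theta_{t-1}+K^{-1}\eps^t\eta_t .
\]
Hence $\eps^t\eta_t\le2K^8\theta_{t-1}\le\theta_t$, which is (a). It follows that $\xi\le2\theta_{t-1}$, and then~\eqref{eq:mass} gives (b).

Finally, (a) says that $\eta_t\le\tau\eps^{-2t}\le\eps$. If $a_t=0$ for some $t$, then \eqref{eq:answer} and~\eqref{eq:decoded} give
\[
1\le K^2(\eta_t+\tau)+\tau\le3K^2\eps<1,
\]
a contradiction.
\end{proof}

\subsection{Proof of the Embedding Lemma (Lemma~\ref{lem:embedding})}\label{sec:hulls}

Let $m$ be the number of variables. Write each constraint as $\ip{\bm v,(\bm z,1)}\ge0$, where $\bm z\in\R^m$ is the vector of variables and $\bm v\in\R^{m+1}$. Let $V$ be the set of all vectors $\bm v$ that can occur. Let $V_A\subseteq V$ consist of Alice's constraints and the public ones, and let $V_B\subseteq V$ consist of Bob's constraints. With $\bm e=(0,\dots,0,1)$, the players form the sets
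\[
X=\{\bm 0\}\cup\{\bm v/\tau:\bm v\in V_A\},\qquad
Y=\{-\bm e\}\cup\{-\bm e-\bm v/\tau:\bm v\in V_B\}.
\]
Both lie in a fixed set $U$ of at most $2|V|+2$ points.

\paragraph{If $\PTR_{k,T}$ equals $0$.}
By Lemma~\ref{lem:sound}, the system $\ip{\bm v,(\bm z,1)}\ge-\tau$, for $\bm v$ in $V_A$ and $V_B$, is infeasible. Farkas' lemma gives multipliers $\lambda_{\bm v}\ge0$ such that $\sum\lambda_{\bm v}\bm v=-\kappa\bm e$ with $\kappa>\tau\sum\lambda_{\bm v}$. Rescale them so that $\kappa=1$. Then $\sum\tau\lambda_{\bm v}<1$, and
\[
\sum_{\bm v\in V_A}\lambda_{\bm v}\bm v\ =\ -\bm e-\sum_{\bm v\in V_B}\lambda_{\bm v}\bm v .
\]
The left side is a convex combination of $X$, with coefficients $\tau\lambda_{\bm v}$ and the remaining weight on $\bm0$. Likewise the right side is a convex combination of $Y$, with the remaining weight on $-\bm e$. So the convex hulls intersect.

\paragraph{If $\PTR_{k,T}$ equals $1$.}
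Let $\bm z$ be the solution from Lemma~\ref{lem:complete}. The linear functional $\ip{\cdot,(\bm z,1)}$ is nonnegative on $X$ and at most $-1$ on $Y$. For large $k$ we have $m+1\le k^3\le K^3$, and so $\|(\bm z,1)\|\le K^3$. The convex hulls are therefore at distance at least $K^{-3}$.

\paragraph{Parameters.}
Every $\bm v\in V$ has norm at most $K^4$, so $U$ lies in the ball of radius $K^5/\tau$. After scaling $U$ into the unit ball, the distance in the second case is at least
\[
\tau K^{-8}=K^{-18T-17}\ge K^{-35T}.
\]
Since $\log K\le\beta\log^{O(1)}k$, this is at least $2^{-\beta T\ell}$ for a suitable $C_0$. The bounds on the dimension and on $|U|$ follow from the counts in Section~\ref{sec:lp}, as $Q^2=4^\beta$. \qed

\section{Communication Complexity Proofs}\label{sec:proofs}

We recall the lifting theorem in Section~\ref{sec:prelim}, prove Proposition~\ref{prop:upper} in Section~\ref{sec:upper}, and prove Theorems~\ref{thm:learning}--\ref{thm:margin} in Section~\ref{sec:lower}.

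\subsection{Preliminaries}\label{sec:prelim}

For a partial Boolean function $F$, let $R^{\rm dt}_{2/5}(F)$ be the least worst-case depth of a randomized decision tree that computes $F$ with error at most $2/5$ on its domain.

\begin{theorem}[Lifting~\cite{CFKMP}]\label{thm:lifting}
There is a constant $C_1$ such that for every partial Boolean function $F$ on $M\ge2$ bits and every $b\ge C_1\log M$,
\[
R(F\circ\IP_b)=\Omega\Bigl(\bigl(R^{\rm dt}_{2/5}(F)-O(1)\bigr)\cdot b\Bigr).
\]
\end{theorem}

This is a special case of the main theorem of~\cite{CFKMP}, which is stated for search problems and so covers partial functions. The inner product has discrepancy at most $2^{-b/2}$. For this gadget the theorem compares protocols of error $1/3$ with decision trees of error $1/3+2^{-b/16}$, which is at most $2/5$ once $C_1\ge64$.

\subsection{Upper Bound}\label{sec:upper}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
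The players maintain a convex set of candidate separators $(\bm a,\alpha)\in\R^{d+1}$, initially the ball of radius $2$. In each round they examine its centroid. If $\ip{\bm a,\bm x}>\alpha$ for all $\bm x\in X$ and $\ip{\bm a,\bm y}<\alpha$ for all $\bm y\in Y$, they output $1$. Otherwise one player names a point at which this fails, using $O(\log n)$ bits. They then intersect the candidate set with the closed halfspace of separators that put this point weakly on the correct side.

By Gr\"unbaum's theorem~\cite{Grunbaum}, a closed halfspace that contains the centroid of a convex body contains at least a $1/e$ fraction of its volume. So each round removes at least this fraction. After $O(d\log(2/\gamma))$ rounds the volume is below that of a ball of radius $\gamma/4$, and the players output $0$.

The output $1$ is always correct. Suppose that the hulls are at distance at least $\gamma$. Then some $(\bm a,\alpha)$ with $\|\bm a\|=1$ and $|\alpha|\le1$ separates them with gap $\gamma/2$ on each side. The ball of radius $\gamma/4$ around it lies in the initial set and consists of strict separators. It is never cut, so the players do not output $0$.
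\end{proof}

\subsection{Lower Bounds}\label{sec:lower}

\subsubsection{The Staged Pointer Function}

\begin{lemma}\label{lem:query}
For $k\ge4$ and $1\le T\le k/2$, we have $R^{\rm dt}_{2/5}(\PTR_{k,T})>Tk^2/2000$.
\end{lemma}

\begin{proof}
Choose $c_1,\dots,c_T$ as a uniformly random sequence of distinct columns. Independently for each column $c$, choose $\sigma_1(c),\dots,\sigma_T(c)$ as a uniformly random sequence of distinct rows. We define three kinds of input distributions from these choices. In all of them the notes are independent given the choices.
\begin{itemize}
\item Under $\cD$, we set $Z_t(c,j)=0$ exactly when $c\ne c_t$ and $j=\sigma_t(c)$. Each note $N_{t,c_t}$ is drawn from $\Enc(\sigma_t,1)$, and every other note from $\cU$.
\item $\cD_t$ is the same as $\cD$, except that $N_{t,c_t}$ is drawn from $\Enc(\sigma_t,0)$.
\item $\cN_t$ is the same as $\cD$, except that $N_{t,c_t}$ is drawn from $\cU$ and $Z_t(c_t,\sigma_t(c_t))=0$.
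\end{itemize}
Inputs from $\cD$ are legal with value $1$, and inputs from $\cD_t$ are legal with value $0$. The distribution $\cN_t$ serves only for comparison.

Let $\mathcal A$ be a randomized decision tree of depth at most $Tk^2/2000$ that never repeats a query. Choose a stage $t$ to which it makes at most $k^2/2000$ queries in expectation under $\cD$. Put $m=k^2/200$. Let $\mathcal A'$ follow $\mathcal A$, but abort just before its number of queries to stage $t$ would exceed $m$. By Markov's inequality, $\mathcal A'$ aborts with probability at most $0.1$ under $\cD$.

Call a column $c$ \emph{exposed} in a run of $\mathcal A'$ if the run queries $Z_t(c,\sigma_t(c))$ or makes more than $k$ queries to $N_{t,c}$. Fix the coins of $\mathcal A'$ and all the $c_s$ and $\sigma_s$. By Lemma~\ref{lem:sharing}(ii), every root-to-leaf path on which $c_t$ is not exposed has the same probability under $\cD$, $\cD_t$ and $\cN_t$. After averaging, the probability $\rho$ that $c_t$ is exposed is therefore the same under all three distributions, and
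\begin{equation}\label{eq:advantage}
\Pr_{\cD}[\mathcal A=1]\le\Pr_{\cD}[\mathcal A'=1]+0.1\le\Pr_{\cD_t}[\mathcal A'=1]+\rho+0.1\le\Pr_{\cD_t}[\mathcal A=1]+\rho+0.1 .
\end{equation}

We bound $\rho$ under $\cN_t$. Condition on the coins, on all the notes, and on $c_s$ and $\sigma_s$ for $s\ne t$. The rows $\sigma_t(c)$ are then independent, and each is uniform on a set of $k-T+1>k/2$ rows. We count the exposed columns.
\begin{itemize}
\item At most $m/k$ columns receive more than $k$ queries to their note in stage $t$.
\item At most $4m/k$ columns of $Z_t$ receive more than $k/4$ queries.
\item Consider a query that is among the first $k/4$ to a column of $Z_t$ whose zero has not been found yet. Given the history, that zero is uniform among more than $k/4$ rows, so the query finds it with probability at most $4/k$. In expectation, at most $4m/k$ zeros are found by such queries.
\end{itemize}
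So the expected number of exposed columns is at most $9m/k$. Under the same conditioning, $c_t$ is uniform among more than $k/2$ columns and is independent of the input and of $\sigma_t$. Hence $\rho\le18m/k^2=0.09$.

By~\eqref{eq:advantage}, the acceptance probabilities of $\mathcal A$ under $\cD$ and $\cD_t$ satisfy $\Pr_{\cD}[\mathcal A=1]-\Pr_{\cD_t}[\mathcal A=1]\le0.19$. Error at most $2/5$ would require a difference of at least $0.2$.
\end{proof}

\subsubsection{Convex Set Disjointness}

\begin{proof}[Proof of Theorem~\ref{thm:margin}]
For large $k$ we have $M\le k^4$, so $b=\beta\log^2k$ is at least $C_1\log M$. By Lemma~\ref{lem:query} and Theorem~\ref{thm:lifting}, for all sufficiently large $k$,
\begin{equation}\label{eq:lifted}
R\bigl(\PTR_{k,T}\circ\IP_{\beta\log^2k}\bigr)=\Omega(\beta Tk^2\log^2k).
\end{equation}
It remains to choose $k$, $T$ and $\beta$ in the Embedding Lemma.

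\emph{Dimension.} Let $k$ be the largest power of two with $4k^2\ell\le d$, where $\ell=\log^{C_0}k$. Then $\ell\le\log^{C_0}d$ and $k^2\ge d/(16\log^{C_0}d)$.

\emph{Number of points.} If $n\le d^2$, let $T_0=\min\{k/2,\lfloor n/d\rfloor\}$ and $\beta_0=1$. Then $4^{\beta_0}T_0k^2\ell\le T_0d\le n$. If $n>d^2$, let $T_0=k/2$ and $\beta_0=\lfloor\frac18\log n\rfloor$. Then $4^{\beta_0}T_0k^2\ell\le n^{1/4}d^{3/2}\le n$. In both cases $T_0,\beta_0\ge1$, and
\[
\beta_0T_0\ \ge\ \frac{\min\{n/d,\ k\log n\}}{32\log d}.
\]

\emph{Margin.} Let $B=\lfloor\log(1/\gamma)/\ell\rfloor$, which is at least $1$ if $C\ge C_0$. Take $T=\min\{T_0,B\}$ and $\beta=\min\{\beta_0,\lfloor B/T\rfloor\}$. Then
\[
\tfrac12\min\{\beta_0T_0,\ B\}\ \le\ \beta T\ \le\ B .
\]

With these parameters, Lemma~\ref{lem:embedding} gives a domain of dimension at most $d$, with at most $n$ points and margin at least $2^{-B\ell}\ge\gamma$. Add zero coordinates and unused points to obtain exactly $n$ points in the unit ball of $\R^d$. By~\eqref{eq:lifted},
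\[
R(\CSD_{U,\gamma})=\Omega(\beta Tk^2)\ \ge\ \frac{\min\{n,\ d^{3/2}\log n,\ d\log(1/\gamma)\}}{\log^{O(1)}d}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:margin} with $\log(1/\gamma)=n+\log^Cd$. Every protocol for $\CSD_U$ also solves $\CSD_{U,\gamma}$.
\end{proof}

\subsubsection{Learning Halfspaces}

\begin{proof}[Proof of Theorem~\ref{thm:learning}]
Let $U$ be the domain from Theorem~\ref{thm:main}, and suppose that a proper learning protocol over $U$ has cost $W$. Given $X$ and $Y$, the players run it on the samples $X\times\{+1\}$ and $Y\times\{-1\}$. They answer $0$ if it exceeds $W$ bits or does not output a halfspace. Otherwise each player announces whether the halfspace agrees with his or her sample, and they answer $1$ if both say yes.

If the convex hulls are disjoint, the promise of the learning problem holds, and the answer is $1$ with probability at least $2/3$. If the hulls intersect, no halfspace contains $X$ and avoids $Y$, so the answer is always $0$. Thus $W\ge R(\CSD_U)-2$, and the theorem follows after increasing $C$.
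\end{proof}

\section{Summary and Future Research}

We proved a lower bound of $\tilde\Omega(\min\{n,\ d^{3/2}\log n\})$ for Convex Set Disjointness, LP feasibility and proper learning of halfspaces. It separates proper from improper learning. Up to powers of $\log d$, it settles the complexity of CSD for $n\le d^{3/2}$. Its refinement with a margin settles the complexity on polynomial-size domains for $\log^Cd\le\log(1/\gamma)\le\sqrt d$.

We did not determine the complexity of CSD in general. For large $n$ it lies between $\tilde\Omega(d^{3/2}\log n)$ and $\tilde O(d^2\log n)$. Our construction stops at $3/2$ because each stage permanently occupies about $\sqrt d$ variables. This is a limit of the construction, and we have no matching protocol. By Proposition~\ref{prop:upper}, a polynomially stronger lower bound on polynomial-size domains would need margins far smaller than $2^{-\sqrt d}$.

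Two questions seem to be natural next steps. For $n=d^2$, can a protocol beat sending the whole input by a polynomial factor? And can the iterated construction of~\cite{AKK}, which raises the exponent for partition numbers from $3/2$ to $2-o(1)$, be realized by linear programs?

\appendix
\section{Missing Proofs}\label{app:sharing}

\begin{proof}[Proof of Lemma~\ref{lem:sharing}]
By Linnik's theorem~\cite{Linnik}, there is a prime $q\equiv1\pmod{2k}$ with $q\le k^{O(1)}$. In particular $q>2k$, and $\mathbb F_q$ has an element $\omega$ of order $2k$. A note is a list of $2k$ field elements written in binary, so $L=2k\lceil\log q\rceil$. Under $\cU$ these elements are uniform and independent.

To sample $\Enc(\sigma,a)$, choose $g_0,\dots,g_{k-1}\in\mathbb F_q$ uniformly and independently, and set
\[
g_{k+c-1}=2(\sigma(c)-1)+a\qquad\text{for }c\in[k].
\]
Output the values of the polynomial $\sum_{i=0}^{2k-1}g_iz^i$ at $z=1,\omega,\dots,\omega^{2k-1}$. Any $k$ of these values are obtained from $(g_0,\dots,g_{k-1})$ by an invertible Vandermonde matrix and a fixed shift, so they are uniform and independent. Any $k$ bits of the note lie in at most $k$ field elements. This proves (ii).

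The circuit $\Dec$ recovers the coefficients by the inverse fast Fourier transform. It reads $\sigma(c)$ from the binary digits of $g_{k+c-1}$, and $a$ from the lowest digit of $g_k$. This proves (i). The transform uses $O(k\log k)$ field operations in depth $O(\log k)$, and each operation has a Boolean circuit of size $\log^{O(1)}k$. This gives the stated size and depth.
\end{proof}

\end{document}
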